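\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}

\begin{document}

\title{\textbf{Gibbs Measures on Lozenge Tilings without Translation Invariance}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Gibbs measures on uniformly weighted lozenge tilings of the plane, with no invariance assumed. We classify all extremal measures whose height function is bounded from one side, that is, all Gibbs ensembles of nonintersecting lattice paths that have a top path. Up to frozen straight lines, they are indexed by meromorphic functions built from three generating functions of totally positive sequences.

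Some of these measures charge every local pattern and have no translation symmetry, so the analog of the Aizenman--Higuchi theorem fails for lozenge tilings. On the other hand, we prove that every rough extremal measure is translation invariant. The classification rests on a determinant identity that follows from the linear relations for path counts and holds for all boundary conditions.
\end{abstract}

\section{Introduction}

A Gibbs specification that commutes with translations can have Gibbs measures that do not. For the planar Ising model this never happens, by the theorem of Aizenman \cite{Ai} and Higuchi \cite{Hi}. For the planar dimer model the translation invariant measures are known \cite{Sh,KOS}, but little is known about the others; uniqueness questions for them are raised in \cite[Chapter 10]{Sh}. One can break the symmetry by freezing parts of the tiling, or, as Borodin and Shlosman did \cite{BS}, by adding a volume weight. It is natural to ask whether the uniform model has non-invariant states in which nothing is frozen, and what such states look like.

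The main observation of \cite{BS} is that the Gibbs property of a determinantal field follows from linear relations for its kernel. The determinant identities involved are obtained by row operations, so they hold for any solution of those relations. In this paper we use that observation in the opposite direction. We start from an unknown Gibbs measure and derive from the linear relations an identity that does not depend on the boundary conditions. Together with tail triviality, this identity turns out to determine the measure.

\subsection{Paths and Gibbs measures}

A \emph{path} is a function $L:\Z\to\Z$ with steps $\Delta(t)=L(t+1)-L(t)\in\{0,1\}$. It is \emph{straight} if all its steps are equal. A \emph{configuration} is a collection of disjoint paths; this is the same as a lozenge tiling of the plane. Its height function $H$ is defined up to a constant as follows. The difference $H(t,x-1)-H(t,x)$ is the indicator that a path visits $(t,x)$, and $H(t+1,x)-H(t,x)$ is the indicator that a path goes from $(t,x)$ to $(t+1,x+1)$. Height functions are exactly the integer solutions of
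\begin{equation}\label{height}
H(t,x)\le H(t+1,x)\le H(t,x-1)\le H(t,x)+1 .
\end{equation}

A probability measure $\mu$ on configurations is \emph{Gibbs} if its conditional distribution in any finite box, given the outside, is uniform. Every Gibbs measure is a mixture of extremal ones. A Gibbs measure is extremal if and only if it is trivial on the events unaffected by finite modifications, and then its conditional distributions in growing boxes converge to it almost surely \cite[Chapter 7]{Ge}. An extremal measure is \emph{smooth} if the additive constant in $H$ can be chosen, possibly at random, so that $H$ itself has the Gibbs property. Otherwise it is \emph{rough}.

A nonempty configuration has a top path if and only if $H$ is bounded below. We then write $L_1>L_2>\cdots$ for its paths and $\Delta_i$ for their steps. (The symmetries of the tiling give five more classes of this kind.) We call an extremal measure with a top path \emph{regular} if the limits $s_\pm=\lim_{t\to\pm\infty}L_1(t)/t$ exist almost surely and $s_+<s_-$.

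\subsection{The parameters}

For $\varpi=(\alpha,\beta,\gamma)$, where $\alpha,\beta$ are summable nonnegative sequences and $\gamma\ge0$, let
\[
\Psi_\varpi(u)=e^{\gamma u}\prod_j\frac{1+\beta_ju}{1-\alpha_ju}
\]
be the generating function of the corresponding totally positive sequence \cite{Ed,Th}. We call a function \emph{admissible} if it has the form
\begin{equation}\label{F}
F(z)=\mathrm{const}\cdot z^{m_0}(1+z)^{m_1}\,
\frac{\Psi_{\varpi^\infty}(z)\,\Psi_{\varpi^*}\big(\tfrac1{1+z}\big)}{\Psi_{\varpi^0}(1/z)},
\qquad m_0,m_1\in\Z,
\end{equation}
with a positive constant, and with $\beta^0_j,\beta^\infty_j,\alpha^*_j<1$ and $\alpha_i^0\alpha^\infty_j<1$ for all $i,j$. Let $a$ be the largest positive zero of $F$ (or $0$ if there is none), and $b$ its smallest positive pole (or $\infty$). Then $a<b$.

For $z>w>0$ put
\[
E_{z,w}(t,x)=q^x\la^t,\qquad q=\frac zw,\qquad \la=\frac{1+w}{1+z},
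\]
and for a configuration with a top path put
\[
Y(z,w)=\frac{(z-w)^2}{z(1+z)(1+w)}\sum_{i\ge1}\sum_{t\in\Z}E_{z,w}(t,L_i(t)).
\]
We also use the coordinates $q=e^\ka$, $\la=e^{-\ka p}$, with $\ka>0$ and $0<p<1$. In these coordinates $w=(1-\la)/(q\la-1)$ and $z=qw$ are analytic at $\ka=0$, where both equal $p/(1-p)$. Changing the sign of $\ka$ interchanges $z$ and $w$.

\subsection{Main result}

\begin{theorem}\label{main}
\textbf{i)} An extremal Gibbs measure with a top path is either a single configuration of straight paths, or consists of finitely many (possibly no) fixed straight paths lying above a regular measure.

\textbf{ii)} For every admissible $F$ there is exactly one regular measure $\mu_F$ such that
\begin{equation}\label{mainformula}
\E\,Y(z,w)=\frac{F(z)}{F(w)},\qquad a<w<z<b .
\end{equation}

\textbf{iii)} Every regular measure equals $\mu_F$ for an admissible $F$, which is unique up to a constant factor.

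\textbf{iv)} For $F(z)=\exp\big(z-\frac1z+\frac1{1+z}\big)$ the extremal measure $\mu_F$ gives positive probability to every finite pattern that occurs in some tiling, and it is not invariant under any nonzero translation.
\end{theorem}

\begin{theorem}\label{rough}
Every rough extremal Gibbs measure is translation invariant. Hence it is one of the liquid measures of \cite{Sh,KOS}.
\end{theorem}

\noindent\textbf{Comments.} 1. The two theorems leave one class open: smooth measures that have no extreme path in any of the six senses. This class is not empty (Example 3 below), and we do not classify it.

\medskip
\noindent 2. For $\varpi^*=0$ the measure $\mu_F$ is a Schur process \cite{OR}. For $\varpi^0=0$ and $m_0=0$, formula (\ref{F}) gives, in the variable $1+z$, the Edrei--Voiculescu functions that describe Gibbs measures on Gelfand--Tsetlin patterns \cite{Ed,Vo,VK}. Those patterns fill a half-plane bounded by a wall, which makes their partition functions explicit. In Theorem \ref{main} there is no wall, and the boundary conditions are arbitrary.

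\medskip
\noindent 3. For Brownian paths, Aggarwal and Huang \cite{AH} characterized the ensembles whose top path is close to a parabola and asked for a description of all ensembles with a top path. Dimitrov \cite{Di} constructed an infinite-dimensional family of extremal ones. Theorem \ref{main} answers the corresponding question on the lattice.

\medskip
\noindent 4. The results closest to Theorem \ref{rough} are those of Laslier \cite{La}, on stability of liquid local limits under bounded changes of the boundary, and of Aggarwal \cite{Ag}, on local statistics at liquid points of a limit shape. Theorem \ref{rough} assumes nothing about the asymptotic slope.

\medskip
\noindent 5. The transformation in Section \ref{linear} is a lattice form of the binary Darboux transformation \cite{MS}; soliton potentials for Brownian paths appear in \cite{QR}. Identity (\ref{giambelli}) is in the spirit of Giambelli compatibility \cite{BOS}. The principle that extremality should force multiplicativity comes from Vershik and Kerov \cite{VK}.

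\section{Examples}\label{examples}

\textbf{1.} The function $F=1$ corresponds to the frozen configuration $L_i(t)=\min(t,0)-i+1$. Indeed,
\begin{equation}\label{tent}
\sum_tq^{\min(t,0)}\la^t=\frac{(1+z)(1+w)}{z-w},
\end{equation}
so $Y\equiv1$. Translating a measure by $(t_0,x_0)$ multiplies $F$ by $z^{x_0}(1+z)^{-t_0}$. Thus no $\mu_F$ has a translation symmetry.

\medskip
\textbf{2.} We deduce \textbf{iv} from \textbf{ii}. Let $F(z)=\exp(z-\frac1z+\frac1{1+z})$, so that $a=0$ and $b=\infty$. For fixed $q>1$ write $F(z)/F(w)=\sum_s\rho_q(s)\la^s$. A direct computation gives
\[
\log\frac{F(z)}{F(w)}=\frac{q(\la-1)+(\la^{-1}-1)}{q-1}-\Big(q-\frac1q\Big)+\frac{(q-1)^2}q\sum_sq^{\min(s,0)}\la^s .
\]
Thus $\rho_q$ is a positive sequence. One of its convolution factors is the law of a difference $\xi$ of independent Poisson variables with means $\frac q{q-1}$ and $\frac1{q-1}$. By (\ref{mainformula}) and (\ref{tent}),
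\[
A_q(t):=\Big(1-\frac1q\Big)\E\sum_iq^{L_i(t)}=\sum_s\rho_q(s)\,q^{\min(t-s,0)} .
\]
We claim that almost surely
\begin{equation}\label{three}
\lim_{t\to+\infty}L_i(t)=\infty,\qquad\lim_{t\to-\infty}(L_i(t)-t)=\infty,\qquad\lim_{i\to\infty}(L_i(0)+i)=-\infty .
\end{equation}
These limits are monotone and, by extremality, nonrandom.

Suppose that $L_k\le m$. Fix $r>1$, take $t=\lfloor r/\ka\rfloor$ and let $\ka\to0$. Formula (\ref{mainformula}) with $p=1/r$ and Jensen's inequality give $\E q^{L_1(t)}\le e+o(1)$. Hence $A_q(t)\le1+\ka(m+ek)+o(\ka)$. On the other hand,
\[
A_q(t)\ge e^{-(q-1/q)}\Big(1+\frac{(q-1)^2}q\cdot\frac t2\Big)\Pr\Big(\xi\le \frac t2\Big)=1+\ka\Big(\frac r2-2\Big)+o(\ka).
\]
For large $r$ this is a contradiction, which proves the first claim. The reflection $L_i(t)\mapsto L_i(-t)+t$ replaces $F(z)$ by $1/F(1/z)$, a constant multiple of $F$. So it preserves $\mu_F$, and the second claim follows.

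If the third limit were finite, we would have $A_q(0)\ge1-O(\ka)$. But $A_q(0)=\sum_s\rho_q(s)q^{-s/2}\,q^{-|s|/2}$. The sequence $\rho_q(s)q^{-s/2}$ has mass $1+O(\ka)$ and has as a factor a difference of Poisson variables of variance about $2/\ka$. At least half of its mass therefore lies on $|s|\ge c\ka^{-1/2}$, and $A_q(0)\le1-c'\sqrt\ka$. This proves (\ref{three}).

Now take any paths $L'_1>\dots>L'_k$ and any $T$, and put
\begin{align*}
L^-_i(t)&=\max\{L'_j(s)+j-i+\min(t-s,0):\ i\le j\le k,\ |s|\le T\},\\
L^+_i(t)&=\min\{L'_j(s)+j-i+\max(t-s,0):\ j\le\min(i,k),\ |s|\le T\},
\end{align*}
with $\max\emptyset=-\infty$. The configuration $\min(\max(L,L^-),L^+)$ agrees with $L'$ for $i\le k$, $|t|\le T$. It differs from $L$ at finitely many places, by (\ref{three}) and because $L_1(t)-t/2\to-\infty$ as $|t|\to\infty$. By the Gibbs property, agreement with $L'$ has positive probability. Any pattern in a box is obtained by listing the paths that meet the box, followed by one path below it.

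\medskip
\textbf{3.} View a tiling as the boundary of a stack of unit cubes indexed by $(i,j,k)\in\Z^3$, and consider the stack
\[
\{i\le-1,\ k\le0\}\cup\{j\le-1,\ i\le0\}\cup\{k\le-1,\ j\le0\}.
\]
Its only finite modification is the addition of the cube $(0,0,0)$. The uniform measure on these two stacks is smooth and extremal, and it has no extreme path in any of the six senses.

\section{Proof of the Main Result}

In this section we prove Theorem \ref{rough} and part \textbf{i} of Theorem \ref{main}. We also attach to each regular measure an admissible function that determines it. The construction of $\mu_F$ is given in Section \ref{positivity}.

\subsection{Monotonicity. Rough measures.}\label{monotone}

Consider two uniform distributions on height functions with prescribed values outside a finite set, the first boundary data lying below the second. The constraints (\ref{height}) are preserved by taking minima and maxima. By the four functions theorem \cite{AD}, the second distribution stochastically dominates the first, and their marginals $P,P'$ on any finite set satisfy
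\begin{equation}\label{mlr}
P(\xi')P'(\xi)\le P(\xi)P'(\xi')\qquad\text{for }\xi\le\xi' .
\end{equation}
If the two boundary data differ by the constant $1$, this shows that the law of each single coordinate is log-concave. The same statements hold for the coordinates $L_i(t)$.

\medskip
\noindent\emph{Proof of Theorem \ref{rough}.} Let $\mu$ be extremal, and let $H_0$ be the height function of a $\mu$-typical configuration. Let $\mathbb P_n$ be uniform on the height functions equal to $H_0$ outside $[-n,n]^2$. Its increments converge in law to $\mu$. Put $\varepsilon_n=\max_k\mathbb P_n(H(0)=k)$. If $\varepsilon_n\not\to0$, then by log-concavity a subsequence of the $\mathbb P_n$ is tight after centering, and its limit points show that $\mu$ is smooth. So $\varepsilon_n\to0$ for rough $\mu$.

Let $H_0'(t,x)$ be $H_0(t+1,x)$ or $H_0(t,x-1)$, and define $\mathbb P_n'$ accordingly. Its increments converge to the corresponding translate of $\mu$, and $H_0\le H_0'\le H_0+1$. Let $P,P'$ be the marginals on a fixed finite set containing $0$. Take independent $\xi,\tilde\xi\sim P$ and $\xi'\sim P'$. By (\ref{mlr}),
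\begin{align*}
\|P-P'\|_1&\le\sum_{\eta,\eta'}|P(\eta)P'(\eta')-P(\eta')P'(\eta)|\\
&\le2\big[\Pr(\xi\le\xi')-\Pr(\xi'\le\xi)\big]+2\Pr(\xi,\xi'\text{ are incomparable}).
\end{align*}
Since $\xi'$ is stochastically below $\tilde\xi+1$, the bracket is at most $\Pr(\xi\le\tilde\xi+1)-\Pr(\tilde\xi+1\le\xi)$. Two height functions on our set are comparable as soon as their values at $0$ differ by a large enough constant. So both probabilities are $\frac12+O(\varepsilon_n)$, and the last term is $O(\varepsilon_n)$. Hence $\mu$ is translation invariant, and being extremal it is ergodic.

If one of the three lozenge types is absent, no finite modification is possible, so $\mu$ is a point mass and is smooth. Otherwise the slope of $\mu$ is an interior one, and an ergodic Gibbs measure with a given interior slope is unique \cite{Sh,KOS}. $\square$

\subsection{The top path}\label{top}

From now on $\mu$ is extremal and has a top path. Let $\F_n$ be generated by all $L_i(t)$ except those with $i\le n$, $|t|<n$, and write $\E_n=\E(\cdot\mid\F_n)$. The $\sigma$-field $\bigcap\F_n$ is trivial. By Section \ref{monotone} each $L_i(t)$ has a log-concave law, hence exponential tails.

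Put $\chi_i(t)=\Delta_i(t-1)-\Delta_i(t)$. Let us resample $L_1(t),\dots,L_N(t)$ with everything else fixed. The paths with $L_i(t+1)-L_i(t-1)\ne1$ stay in place and have $\chi_i=0$. The others split into independent blocks with consecutive values of $L_i(t-1)$. In a block of size $m$, the top $j$ paths take their upper position, with $\chi=1$, and the rest take the lower one, with $\chi=-1$. Here $j$ is uniform on $\{0,\dots,m\}$, except that $L_{N+1}$ may force $j=m$ in the last block. So in each block the partial sums of $\chi$, counted from the top, have nonnegative means. We get
\begin{equation}\label{V}
V(t,x):=\E\sum_{i:\,L_i(t)\ge x}\chi_i(t)\ \ge\ 0,
\end{equation}
because a path whose two positions are $x-1$ and $x$ is counted only when $\chi=1$. We also get that $\bar L(t)=\E L_1(t)$ is concave. Let $s_+\le s_-$ be its slopes at $+\infty$ and $-\infty$.

Next we reveal $L_1(0),L_1(\pm1),\dots,L_1(t)$ one at a time, as in \cite{CEP}. By monotonicity, the conditional mean of $L_1(t)$ is $1$-Lipschitz in $L_1(0)$ and changes by at most $1$ at each later step. Azuma's inequality gives, for small $|\theta|$,
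\begin{equation}\label{azuma}
\E\,e^{\theta(L_1(t)-\bar L(t))}\le Ce^{\theta^2|t|/2}.
\end{equation}
In particular $L_1(t)/t\to s_\pm$ almost surely.

Suppose that $s_+=s_-=s$. Then $\E\chi_1(t)=0$, so $L_1$ is never forced by $L_2$, and its law is invariant under flips of corners. Thus $L_1$ is a uniform bridge on every interval. If $0<s<1$, this makes $\max_k\Pr(L_1(0)=k)$ arbitrarily small, which is absurd. So $L_1$ is a fixed straight path. A straight path imposes no constraint on the resampling of lower paths. We may therefore delete it and repeat the argument. This proves \textbf{i}.

For the rest of this section $\mu$ is regular. Fix $p_0\in(s_+,s_-)$ and put $y=p_0/(1-p_0)$. By (\ref{azuma}) there are $\eta,\theta>0$ such that
\begin{equation}\label{h}
\E\,e^{\theta h}<\infty,\qquad h=\sup_t\big(L_1(t)-p_0t+\eta|t|\big).
\end{equation}
There are infinitely many paths, since otherwise the resampling above would make $\E\sum_iL_i(t)$ affine in $t$, contrary to (\ref{h}). For $z>w$ close to $y$ we have
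\begin{equation}\label{dom}
\sum_t\sum_{x\le L_1(t)}E_{z,w}(t,x)\le C\ka^{-2}e^{\ka h}.
\end{equation}
So any given moment of this sum is finite if $z$ and $w$ are close enough to $y$.

For a function $f$ on $\Z^2$ put
\[
\Lambda_n(f)=\sum_{i\le n}\ \sum_{-n\le t<n}\big[f(t,L_i(t)-\Delta_i(t))-f(t+1,L_i(t))\big],
\]
and let $\Lambda(f)$ be the unrestricted sum. Then
\begin{equation}\label{LambdaY}
\Lambda(E_{z,w})=Y(z,w)=\Big(1-\frac1q\Big)\sum_{i,t}\chi_i(t)E_{z,w}(t,L_i(t)).
\end{equation}
Indeed, let $A$ and $B$ be the sums of $E_{z,w}$ over the starting points of the horizontal and of the ascending steps. Telescoping along the paths gives $(\la-1)A+(q\la-1)B=0$, that is, $B=wA$. Then $\Lambda(E_{z,w})=(1-\la)A+(q^{-1}-\la)B=Y$. The last expression in (\ref{LambdaY}) results from shifting $t$ in the second term of $\Lambda$.

\subsection{Linear relations}\label{linear}

Condition on $\F_n$. Call a site $(t,x)$ with $|t|\le n$ \emph{allowed} if $x>L_{n+1}(t)$. We consider functions that vanish at all other sites and satisfy, at the allowed ones, either of the relations
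\begin{align}
\psi(t+1,x)&=\psi(t,x)+\psi(t,x-1),\label{fwd}\\
\phi(t,x)&=\phi(t+1,x)+\phi(t+1,x+1).\label{bwd}
\end{align}
These are the relations of \cite[Theorem 1]{BS} for uniform weights. Let $\psi_w$ solve (\ref{fwd}) and $\phi_z$ solve (\ref{bwd}), with
\[
\psi_w(-n,x)=w^{-x}(1+w)^{-n}\mathbf 1_{x>L_1(-n)},\qquad\phi_z(n,x)=z^x(1+z)^{-n}\mathbf 1_{x>L_1(n)} .
\]
Put $\Omega_{z,w}(t,x)=\sum_{x'\le x}\phi_z(t,x')\psi_w(t,x')$. Given $z_1,\dots,z_m$, $w_1,\dots,w_m$ and formal variables $\epsilon_1,\dots,\epsilon_m$, put
\[
\tau(t,x)=\det\big[\delta_{kl}+\epsilon_k\Omega_{z_k,w_l}(t,x)\big]_{k,l=1}^m .
\]
We will show that there is an $\F_n$-measurable function $M_n(z,w)$ such that
\begin{equation}\label{soliton}
\E_n\exp\Lambda_n(\log\tau)=\det\big[\delta_{kl}+\epsilon_kM_n(z_k,w_l)\big]_{k,l=1}^m .
\end{equation}

Let $\phi$ be the column $(\epsilon_k\phi_{z_k})$ and $\psi$ the row $(\psi_{w_l})$. Fix an allowed site $(-n,c)$ with $c\le L_1(-n)$. Let $G(t,x)$ be the number of allowed paths from $(-n,c)$ to $(t,x)$; it solves (\ref{fwd}). Consider the row $r=(\psi,G)$ and the $m\times(m+1)$ matrix
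\[
R(t,x)=\big(I,\,-\phi(-n,c)\big)+\sum_{x'\le x}\phi(t,x')\,r(t,x').
\]
The determinant of its first $m$ columns is $\tau$. Summation by parts in (\ref{fwd}) and (\ref{bwd}) gives
\begin{equation}\label{Rsteps}
R(t+1,x)=R(t,x-1)+\phi(t+1,x)\,r(t,x)=R(t,x)-\phi(t+1,x+1)\,r(t,x).
\end{equation}
Let $D(t,x)$ be the determinant of $R(t,x)$ with the row $r(t,x)$ appended. It does not change if $R(t,x)$ is replaced by $R(t,x-1)$. We claim that at each allowed site $(t+1,x)$,
\begin{equation}\label{newrelation}
\tau(t,x-1)D(t+1,x)=\tau(t+1,x-1)D(t,x)+\tau(t+1,x)D(t,x-1).
\end{equation}
Write $R=R(t,x-1)$, $f=\phi(t+1,x)$, $r_1=r(t,x)$ and $r_2=r(t,x-1)$. By (\ref{Rsteps}), $R(t+1,x)=R+fr_1$ and $R(t+1,x-1)=R-fr_2$. Also $r(t+1,x)=r_1+r_2$. Using row operations, and adding multiples of the first $m$ columns to the last one, we may assume that $R=(I,0)$. Write $r_j=(\psi_j,d_j)$. Then
\begin{gather*}
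D(t,x)=d_1,\qquad D(t,x-1)=d_2,\\
\tau(t+1,x)=1+\psi_1f,\qquad\tau(t+1,x-1)=1-\psi_2f,\\
D(t+1,x)=(1+\psi_1f)(d_1+d_2)-(\psi_1+\psi_2)f\,d_1 ,
\end{gather*}
which gives (\ref{newrelation}).

Put $\tilde G(t,x)=D(t,x)/(\tau(t,x-1)\tau(t,x))$. Relation (\ref{newrelation}) says that $\tilde G$ satisfies the weighted form of (\ref{fwd}) in which a step $\Delta\in\{0,1\}$ from $(t,x)$ has weight $\tau(t,x-\Delta)/\tau(t+1,x)$. Moreover, $\tilde G$ vanishes at the sites that are not allowed.

At time $-n$ we have $\tilde G=\delta_c$. Indeed, for $x\le L_1(-n)$ we have $\psi=0$ and $\tau=1$, and for larger $x$ the last column of the matrix defining $D$ vanishes. So $\tilde G$ is the weighted count of allowed paths from $(-n,c)$. At time $n$ and for $x\le L_1(n)$ the sum in $R$ vanishes, whence
\[
\tilde G(n,x)=G(n,x)+\psi(n,x)\,\phi(-n,c).
\]

Let $\mathbf G$ and $\tilde{\mathbf G}$ be the matrices of the two path counts from the points $L_i(-n)$ to the points $L_j(n)$, $i,j\le n$. By the Lindstr\"om--Gessel--Viennot lemma, the left side of (\ref{soliton}) equals $\det\tilde{\mathbf G}/\det\mathbf G$. The matrices differ by a sum of $m$ terms of rank one. So (\ref{soliton}) holds with
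\[
M_n(z,w)=\sum_{i,j}\psi_w(n,L_j(n))\,(\mathbf G^{-1})_{ji}\,\phi_z(-n,L_i(-n)).
\]

\subsection{Infinite volume}

Expand $\log\tau$ in traces and take the coefficient of $\epsilon_1\cdots\epsilon_m$ in (\ref{soliton}). We get
\begin{equation}\label{finite}
\E_n\sum_{\pi\in S_m}\operatorname{sgn}\pi\prod_{\zeta}\Lambda_n\Big(\prod_{k\in\zeta}\Omega_{z_k,w_{\pi(k)}}\Big)=\det\big[M_n(z_k,w_l)\big],
\end{equation}
where $\zeta$ runs over the cycles of $\pi$. For $m=1$ this reads $M_n(z,w)=\E_n\Lambda_n(\Omega_{z,w})$.

Take all the parameters close to $y$, with $\min z_k>\max w_l$. The ratio of $\phi_z(t,x)$ to $z^x(1+z)^{-t}$ is the probability that a Bernoulli walk of slope $z/(1+z)$, started at $(t,x)$, stays above $L_{n+1}$ and ends above $L_1(n)$. This slope exceeds $s_+$, and $L_{n+1}\le L_1-n$. So the probability tends to $1$ almost surely as $n\to\infty$. The same holds for $\psi_w$, with time reversed. Thus
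\[
0\le\Omega_{z,w}\le\frac z{z-w}E_{z,w},\qquad\Omega_{z,w}\to\frac z{z-w}E_{z,w}\quad\text{pointwise}.
\]
By (\ref{h}) and (\ref{dom}), the variables under $\E_n$ converge almost surely and are dominated by an integrable variable. Since $\bigcap\F_n$ is trivial, their conditional expectations converge to the expectations of the limits. With $\N(z,w)=\E\,Y(z,w)$ we obtain
\begin{equation}\label{giambelli}
\E\sum_{\pi\in S_m}\frac{\operatorname{sgn}\pi}{\prod_k(z_k-w_{\pi(k)})}\prod_\zeta\Lambda\Big(\prod_{k\in\zeta}E_{z_k,w_k}\Big)=\det\Big[\frac{\N(z_k,w_l)}{z_k-w_l}\Big].
\end{equation}

A product of the functions $E_{z_k,w_k}$ is again of the form $E_{z,w}$. The identity permutation in (\ref{giambelli}) gives the Laplace transform of the $m$-point correlation function of the set $\{(t,L_i(t))\}$, on an open set of exponents. The other permutations involve only lower correlation functions. By induction on $m$, we conclude:
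\begin{equation}\label{unique}
\text{\emph{a regular measure is determined by $\N$ near $(y,y)$.}}
\end{equation}

\subsection{Multiplicativity}\label{mult}

Put $X_k=Y(z_k,w_k)/(z_k-w_k)$ and $\N_{12}=\E\Lambda(E_{z_1,w_1}E_{z_2,w_2})$. For $m=2$, identity (\ref{giambelli}) is
\begin{equation}\label{cov}
\operatorname{Cov}(X_1,X_2)=\frac{\N_{12}-\N(z_1,w_2)\N(z_2,w_1)}{(z_1-w_2)(z_2-w_1)} .
\end{equation}
Fix $w_1<y<z_2$ and solve (\ref{cov}) for $\N(z_1,w_2)$. All other terms are analytic in $(z_1,w_2)$ near $(y,y)$, being given by convergent Laplace transforms, and $\N(z_2,w_1)>0$. So $\N$ extends analytically across the diagonal. When $z_1=w_2$ we have $\N_{12}=\N(z_2,w_1)$. Hence $\N=1$ on the diagonal.

Write $N(\ka,p)$ for $\N$ in the coordinates $(\ka,p)$. With equal arguments, (\ref{cov}) gives
\begin{equation}\label{second}
\E\,Y^2=N(2\ka,p).
\end{equation}
Since $N$ is analytic and $N(0,p)=1$, we get $\operatorname{Var}Y=O(\ka^2)$.

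Now let $(z_1,w_1)$ have coordinates $(\ka,p)$, with $p$ fixed and $\ka\to0$. Then $X_1-\E X_1$ is bounded in $L^2$. The terms of $X_1$ with $i\le n$, $|t|<n$ are $O(\ka)$ in $L^2$, and the other terms are $\F_n$-measurable. So every weak limit point of $X_1-\E X_1$ is measurable with respect to $\bigcap\F_n$, and therefore equals zero. Thus the left side of (\ref{cov}) tends to zero, and
\[
\N(z,w)=\N(z,y')\N(y',w),\qquad w<y'<z,\quad y'=\frac p{1-p}.
\]
By analyticity this holds for all arguments near $y$. Therefore
\begin{equation}\label{ratio}
\N(z,w)=\frac{F(z)}{F(w)},\qquad\text{where }F(z)=\N(z,y).
\end{equation}
Put $g(p)=y'F'(y')/F(y')$. Since $\log N$ is odd in $\ka$,
\begin{equation}\label{expansion}
N(\ka,p)=\exp\big(\ka g(p)+O(\ka^3)\big).
\end{equation}
In particular $g(p)=\lim_{\ka\to0}(N(\ka,p)-1)/\ka$. As $p_0$ was arbitrary, $g$ is an analytic function on all of $(s_+,s_-)$ that depends only on $\mu$.

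\subsection{Zeros and poles}\label{zeros}

We now prove that the function $F$ in (\ref{ratio}) is admissible.

\medskip
\textbf{1. }\emph{An integral representation.} By (\ref{V}) and (\ref{LambdaY}),
\[
N(\ka,p)=(1-e^{-\ka})^2\sum_{t,x}V(t,x)e^{-\ka\ell_p(t,x)},\qquad\ell_p(t,x)=pt-x .
\]
Differentiating twice in $p$ and using (\ref{expansion}), we find that for $p$ near $p_0$,
\begin{equation}\label{abel}
\lim_{\ka\to0}\ka^3\sum_{t,x}t^2V(t,x)e^{-\ka\ell_p(t,x)}=g''(p).
\end{equation}
Write $\ell=\ell_{p_0}$. Outside the cone $\mathcal C=\{\ell\ge\eta|t|/2\}\setminus\{0\}$ the function $V(t,x)\le\E(L_1(t)-x+1)_+$ decays exponentially, by (\ref{h}). So the sum may be restricted to $\mathcal C$, where $\ell/2\le\ell_p\le2\ell$.

By (\ref{abel}), the sums of $t^2V\ell^{-3}$ over the shells $2^j\le\ell<2^{j+1}$ are bounded. Average (\ref{abel}) over $\ka\in[1/T,\ka_0]$ with respect to $d\ka/\ka$, for a small fixed $\ka_0$. The bound on the shells lets us replace $\int_{1/T}^{\ka_0}\ka^2e^{-\ka\ell_p}d\ka$ by $2\ell_p^{-3}\mathbf 1_{\ell\le T}$, with a total error $O(1)$ in the sum. Hence
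\[
g''(p)=\lim_{T\to\infty}\frac1{\log T}\sum_{(t,x)\in\mathcal C,\ \ell\le T}\frac{2t^2V(t,x)}{(pt-x)^3}.
\]
The expression under the limit is the integral of $2\ell_p^{-3}$ against a positive measure of bounded mass on the compact set $\mathcal C\cap\{\ell=1\}$. Pass to a weak limit and use $\sigma=x/t$ as a coordinate on this set. We get
\begin{equation}\label{rep}
g''(p)=2\gamma^*+\int_{\sigma<p_0}\frac{2\,\omega(d\sigma)}{(p-\sigma)^3}+\int_{\sigma>p_0}\frac{2\,\omega(d\sigma)}{(\sigma-p)^3}.
\end{equation}
Here $\gamma^*\ge0$ comes from the point $t=0$. The measure $\omega$ is positive, vanishes near $p_0$, and satisfies $\int(1+|\sigma|)^{-3}d\omega<\infty$. Consequently $F$ extends to a holomorphic function without zeros on the union of $\C\setminus\R$ and a neighborhood of $y$.

\medskip
\textbf{2. }\emph{Continuation across the real line.} Let $\mathcal B$ be the set of pairs $(e^\ka,e^{-\ka p})$ with $\ka>0$ small and $p$ near $p_0$. The series defining $\N(z,w)$ converges, and is holomorphic, on the set $\mathcal T$ of complex $(z,w)$ with $(|q|,|\la|)\in\mathcal B$.

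A point $w$ of a given open half-plane is described by the two numbers $|w|$ and $|1+w|$. They are subject only to being, together with $1$, the sides of a nondegenerate triangle. For given $(|q|,|\la|)$ the corresponding numbers for $z$ are $|q||w|$ and $|1+w|/|\la|$. All the triangle inequalities are linear in $(|w|,|1+w|)$. So the part of $\mathcal T$ where $z$ and $w$ lie in prescribed half-planes has nonempty convex fibers over $\mathcal B$, and is connected. It has real points near $(y,y)$ in its closure. Hence (\ref{ratio}) holds for all non-real $z,w$ with $(z,w)\in\mathcal T$.

Take $(q,\la)=(e^\ka,e^{-\ka p_0})$ with $\ka$ small. It corresponds to a real pair $(z_0,w_0)$ close to $(y,y)$. Let $s\in(-1,0)\cup(y,\infty)$. Then $1$, $q|s|$, $|1+s|/\la$ are the sides of a nondegenerate triangle. Indeed, only one of the three inequalities degenerates as $\ka\to0$. For $s<0$ it holds because $q>1>\la$, and for $s>y$ it is equivalent to $s>w_0$. So there is a non-real $z$ with $(z,s)\in\mathcal T$. The function $w\mapsto\N(z,w)/F(z)$ then continues $1/F$ holomorphically across $s$.

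Likewise, let $s\in(-\infty,-1)\cup(0,y)$. Then $1$, $|s|/q$, $\la|1+s|$ are the sides of a nondegenerate triangle. The critical inequality now follows from $q\la>1>\la$ if $s<-1$, and from $s<z_0$ if $s>0$. So $F$ continues holomorphically across $s$.

Thus $F$ is a single-valued meromorphic function on $\C\setminus\{0,-1\}$. Its zeros lie in $(-\infty,-1)\cup(0,y)$, and its poles in $(-1,0)\cup(y,\infty)$.

\medskip
\textbf{3. }\emph{The product formula.} A zero or pole $s$ of $F$ of multiplicity $k$ gives a simple pole of $g$ at $\sigma=s/(1+s)$, with residue $\pm k\sigma(1-\sigma)$. By Stieltjes inversion in (\ref{rep}), the measure $\omega$ consists of atoms of mass $k|\sigma(1-\sigma)|$ at these points, and possibly of atoms $\gamma^0$ at $0$ and $\gamma^\infty$ at $1$. The integrability of $\omega$ says that $\sum|s|$, $\sum|s|^{-1}$ and $\sum|1+s|$ converge, when taken over the zeros and poles near $0$, $\infty$ and $-1$ respectively.

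Assign to $\varpi^0$ the positive zeros and the poles in $[-\frac12,0)$. Assign to $\varpi^\infty$ the positive poles and the zeros in $(-\infty,-2]$, and to $\varpi^*$ all the rest. Together with $\gamma^0,\gamma^\infty,\gamma^*$, this defines an admissible function $F_0$ with $m_0=m_1=0$. The functions $g$ of $F$ and of $F_0$ have the same second derivative (\ref{rep}), so they differ by an affine function of $p$. Therefore $F/F_0=\mathrm{const}\cdot z^{m_0}(1+z)^{m_1}$ with real exponents. These are integers because $F$ is single-valued. Hence $F$ is admissible, and $a<y<b$.

\section{Positivity}\label{positivity}

It remains to construct, for each admissible $F$, an extremal Gibbs measure satisfying (\ref{mainformula}). As in \cite{BS}, we obtain it as a limit of Schur processes.

\medskip
\textbf{1. }\emph{The case $\varpi^*=0$, $m_0=m_1=0$.} Let $s_\nu(\varpi)\ge0$ be the Schur function under the specialization for which $\Psi_\varpi$ generates the complete symmetric functions. Consider sequences of partitions $\nu(t)$, $t\in\Z$, that grow by a vertical strip at each step away from $t=0$. Give the restriction of such a sequence to $[-T,T]$ a probability proportional to
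\[
s_{\nu(-T)}(\varpi^\infty)\,s_{\nu(T)}(\varpi^0).
\]
By the Cauchy identity and the Pieri rule, the conditions $\alpha^0_i\alpha^\infty_j<1$ and $\beta^0_j,\beta^\infty_j<1$ make these laws normalizable and consistent. The paths
\[
L_i(t)=\min(t,0)+\nu_i(t)-i+1
\]
are disjoint. They form a Gibbs ensemble, since the weight depends only on the two ends.

The law of $\nu(t)$ is a Schur measure, proportional to $s_\nu(\varpi)s_\nu(\varpi')$. Here $(\varpi,\varpi')$ is obtained from $(\varpi^\infty,\varpi^0)$ by appending $|t|$ parameters $\beta=1$, to the first entry if $t>0$ and to the second if $t<0$. Summing Okounkov's formula \cite{Ok} for the density of a Schur measure gives, for $q>1$,
\[
\E\sum_iq^{\nu_i-i+1}=\frac q{q-1}\oint\frac{\Phi(qw)}{\Phi(w)}\frac{dw}{2\pi iw},\qquad\Phi(z)=\frac{\Psi_\varpi(z)}{\Psi_{\varpi'}(1/z)} .
\]
The contour encloses $0$ and the singularities coming from $\varpi'$, and no others. This holds when $\varpi'$ is scaled by a small factor. It extends to the factor $1$ by Pringsheim's theorem, because the unnormalized left side is a power series in that factor with nonnegative coefficients.

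Let $a<w_0<z_0<b$ and $q=z_0/w_0$. The circle on which $|(1+w)/(1+qw)|$ equals $(1+w_0)/(1+z_0)$ meets the real axis at $w_0$ and at a point of $(-1,-1/q)$. So it is a suitable contour for all $t$ at once. With $z=qw$ we obtain
\begin{align*}
\E\sum_iq^{L_i(t)}&=\frac q{q-1}\oint\frac{F(z)}{F(w)}\,\la^{-t}\frac{dw}{2\pi iw}\\
&=\oint\frac{z(1+z)(1+w)}{(z-w)^2}\,\frac{F(z)}{F(w)}\,\frac{d\la}{2\pi i\la^{t+1}},
\end{align*}
the last integral being over a positively oriented circle centered at $\la=0$. This is (\ref{mainformula}).

\medskip
\textbf{2. }\emph{The general case.} Translations produce any $m_0$ and $m_1$. The identities
\[
1+\frac\beta{1+z}=\frac{1+\beta}{1+z}\Big(1+\frac z{1+\beta}\Big),\qquad
\Big(1-\frac\alpha{1+z}\Big)^{-1}=\frac{1+z}z\Big(1+\frac{1-\alpha}z\Big)^{-1}
\]
move any finite number of parameters from $\varpi^*$ to $\varpi^\infty$ and $\varpi^0$, at the cost of a translation. (The same device is used in \cite{BS}.)

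Define $F_n$ by keeping the first $n$ parameters $\alpha_j^*,\beta_j^*$ and replacing $\gamma^*$ by $n$ parameters $\beta=\gamma^*/n$. Then $F_n\to F$ on $(a,b)$, and each $F_n$ comes from a Gibbs measure. Let $\mu$ be a weak limit point of these measures. It is Gibbs. The Laplace transforms of the densities converge on an open set of exponents, so (\ref{mainformula}) passes to the limit. In particular, $\mu$-almost every configuration is empty or has a top path.

\medskip
\textbf{3. }\emph{Extremality.} Decompose $\mu=\int\mu_u\,du$ into extremal measures. By the finiteness of (\ref{mainformula}), almost every $\mu_u$ is either the empty configuration or a regular measure with $s_+\le\frac a{1+a}$ and $s_-\ge\frac b{1+b}$.

Fix $p$ with $a<p/(1-p)<b$. The functions $N_u(\ka,p)$ of almost all components are finite and analytic on a common interval $0<\ka<2\ka_1$. Each component satisfies (\ref{second}) for small $\ka$. The Laplace transform of a positive measure is singular at each finite endpoint of its interval of convergence, so (\ref{second}) holds for all $\ka<\ka_1$. This identity is linear in the measure, so it holds for $\mu$ as well. The function $N$ of $\mu$ satisfies (\ref{expansion}) by (\ref{mainformula}). Hence
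\[
\int\big(N_u(\ka,p)-N(\ka,p)\big)^2du\le\operatorname{Var}_\mu Y=N(2\ka,p)-N(\ka,p)^2=O(\ka^3).
\]
Divide by $\ka^2$ and apply Fatou's lemma. The empty configuration, for which $N_u=0$, must have probability zero, and $g_u(p)=g(p)$ for almost every $u$. Taking all rational $p$, we see that the function of $\mu_u$ is a constant multiple of $F$. By (\ref{unique}) almost all components coincide, so $\mu$ is extremal and regular. Together with (\ref{unique}), this proves \textbf{ii}.

Finally, let $\mu$ be any regular measure. Sections \ref{mult} and \ref{zeros} provide an admissible $F$, with $a<y<b$, such that $\mu$ and $\mu_F$ have the same function $\N$ near $(y,y)$. By (\ref{unique}), $\mu=\mu_F$. The analytic function $g$ depends only on $\mu$, and it determines $F$ up to a constant factor. This proves \textbf{iii}. Part \textbf{iv} was derived in Section \ref{examples}. $\square$

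\begin{thebibliography}{KOS}

\bibitem[Ag]{Ag} A. Aggarwal, \emph{Universality for lozenge tiling local statistics}, Ann. of Math. 198 (2023); arXiv:1907.09991.

\bibitem[AH]{AH} A. Aggarwal and J. Huang, \emph{Strong characterization for the Airy line ensemble}, arXiv:2308.11908.

\bibitem[AD]{AD} R. Ahlswede and D. E. Daykin, \emph{An inequality for the weights of two families of sets, their unions and intersections}, Z. Wahrsch. Verw. Gebiete 43 (1978).

\bibitem[Ai]{Ai} M. Aizenman, \emph{Translation invariance and instability of phase coexistence in the two dimensional Ising system}, Comm. Math. Phys. 73 (1980).

\bibitem[BOS]{BOS} A. Borodin, G. Olshanski and E. Strahov, \emph{Giambelli compatible point processes}, Adv. in Appl. Math. 37 (2006).

\bibitem[BS]{BS} A. Borodin and S. Shlosman, \emph{Gibbs ensembles of nonintersecting paths}, Comm. Math. Phys. 293 (2010); arXiv:0804.0564.

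\bibitem[CEP]{CEP} H. Cohn, N. Elkies and J. Propp, \emph{Local statistics for random domino tilings of the Aztec diamond}, Duke Math. J. 85 (1996).

\bibitem[Di]{Di} E. Dimitrov, \emph{Airy wanderer line ensembles}, arXiv:2408.08445; \emph{Structural properties of the Airy wanderer line ensembles}, arXiv:2512.20593.

\bibitem[Ed]{Ed} A. Edrei, \emph{On the generating function of a doubly infinite, totally positive sequence}, Trans. Amer. Math. Soc. 74 (1953).

\bibitem[Ge]{Ge} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, de Gruyter, 1988.

\bibitem[Hi]{Hi} Y. Higuchi, \emph{On the absence of non-translation invariant Gibbs states for the two-dimensional Ising model}, in: Random Fields (Esztergom, 1979), North-Holland, 1981.

\bibitem[KOS]{KOS} R. Kenyon, A. Okounkov and S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006).

\bibitem[La]{La} B. Laslier, \emph{Local limits of lozenge tilings are stable under bounded boundary height perturbations}, arXiv:1709.01370.

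\bibitem[MS]{MS} V. B. Matveev and M. A. Salle, \emph{Darboux Transformations and Solitons}, Springer, 1991.

\bibitem[Ok]{Ok} A. Okounkov, \emph{Infinite wedge and random partitions}, Selecta Math. 7 (2001).

\bibitem[OR]{OR} A. Okounkov and N. Reshetikhin, \emph{Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram}, J. Amer. Math. Soc. 16 (2003).

\bibitem[QR]{QR} J. Quastel and C. A. Rodriguez, \emph{Airy path integral representation for the Kadomtsev--Petviashvili equation}, arXiv:2611.31500.

\bibitem[Sh]{Sh} S. Sheffield, \emph{Random Surfaces}, Ast\'erisque 304 (2005).

\bibitem[Th]{Th} E. Thoma, \emph{Die unzerlegbaren, positiv-definiten Klassenfunktionen der abz\"ahlbar unendlichen, symmetrischen Gruppe}, Math. Z. 85 (1964).

\bibitem[VK]{VK} A. M. Vershik and S. V. Kerov, \emph{Characters and factor representations of the infinite unitary group}, Soviet Math. Dokl. 26 (1982).

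\bibitem[Vo]{Vo} D. Voiculescu, \emph{Repr\'esentations factorielles de type $\mathrm{II}_1$ de $U(\infty)$}, J. Math. Pures Appl. 55 (1976).

\end{thebibliography}

\end{document}
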